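\documentclass[12pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wt}{wt}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathcal R}
\newcommand{\inv}{^{-1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\la}{\left\langle}
\newcommand{\ra}{\right\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
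\newtheorem{step}{Step}
\newtheorem{qu}[thm]{Question}
\newtheorem{df}[thm]{Definition}
\newtheorem*{rmq}{Remark}
\newtheorem*{conj}{Conjecture}

\title{On discrete non-amenable subgroups of the hyperfinite full group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the full group of the ergodic hyperfinite pmp equivalence relation contains a discrete non-amenable subgroup. This refutes the strengthening of a conjecture of Thom that was suggested by Alekseev, Carderi, Thom and Tucker-Drob. More precisely, we build a finitely generated non-amenable torsion group which has, for every $\epsilon>0$, an ergodic action with hyperfinite orbit equivalence relation in which no non-trivial element fixes a set of measure greater than $\epsilon$. The action comes from a non-amenable group with a random amenable quotient in which each non-trivial element survives with probability at least $1-\epsilon$. We deduce that the full group of a pmp equivalence relation has a discrete non-amenable subgroup iff the relation is not finite. We also obtain a non-amenable group all of whose simple or just-infinite subquotients are amenable.
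\end{abstract}

\tableofcontents

\section{Introduction}

A probability measure-preserving (pmp) action of a countable group on a standard probability space $(X,\mu)$ cuts $X$ into orbits. Orbit equivalence theory asks which properties of the group can be read from the resulting equivalence relation, and amenability is the basic example. Call a pmp equivalence relation \textbf{hyperfinite} if, up to a null set, it is an increasing union of equivalence relations with finite classes. Ornstein and Weiss proved that every pmp action of an amenable group generates a hyperfinite relation \cite{OW}. Conversely, a group with a \textit{free} pmp action generating a hyperfinite relation must be amenable \cite[Sec. 9]{KM}. By a theorem of Dye \cite{Dye}, a non-atomic space carries only one ergodic hyperfinite pmp equivalence relation up to isomorphism, and we denote it by $\RR_0$.

The converse above fails for actions which are merely faithful, so one would like to know how much freeness it requires. The natural setting for this question is the \textbf{full group} $[\RR]$ of a pmp equivalence relation $\RR$, which consists of the measure-preserving bijections of $X$ that keep almost every point in its $\RR$-class. It is a Polish group for the bi-invariant \textbf{uniform metric}
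$$d_u(g,h)=\mu(\{x\in X: gx\neq hx\}).$$
As a topological group, $[\RR]$ detects hyperfiniteness.

\begin{thm}[{Giordano-Pestov \cite{GP} in the ergodic case, Le Ma\^itre \cite[Sec. 8]{LM}}]
A pmp equivalence relation is hyperfinite iff its full group is amenable, iff its full group is extremely amenable.
\end{thm}

Amenability of a topological group need not pass to its subgroups, and $[\RR_0]$ does contain dense free subgroups of rank two \cite[Sec. 1.2]{LM}. In a locally compact group, amenability at least passes to discrete subgroups. The purpose of this article is to show that in $[\RR_0]$ it does not.

\subsection{Discrete subgroups of the hyperfinite full group}

Following \cite{ACTT}, we say that a subgroup of $[\RR]$ is $\delta$\textbf{-discrete} if each of its non-trivial elements moves a set of measure at least $\delta$. A subgroup is discrete iff it is $\delta$-discrete for some $\delta>0$, and a countable subgroup is $1$-discrete iff it acts freely. If a subgroup of $[\RR_0]$ is $\delta$-discrete, then its diagonal action on $X^k$ still generates a hyperfinite relation, and the fixed point sets of its non-trivial elements have measure at most $(1-\delta)^k$. So discrete subgroups of $[\RR_0]$ have hyperfinite actions which are as close to being free as we wish, \textit{uniformly} over the group. One may therefore expect them to behave like groups acting freely. The first statement in this direction is recorded in \cite[Sec. 1.2]{LM}.

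\begin{conj}[Thom]
No discrete subgroup of $[\RR_0]$ is isomorphic to the free group on two generators.
\end{conj}

Alekseev, Carderi, Thom and Tucker-Drob studied discrete subgroups of full groups in \cite{ACTT}. They proved that a faithful discrete ergodic action of a mixed identity free group is $1/2$-discrete, and that it is free if it is moreover compact. They also suggested, after their Question 1.5, that \textit{every} discrete subgroup of $[\RR_0]$ might be amenable. Our main result shows that this is false, even for ergodic subgroups. We write $\Fix(g)$ for the set of fixed points of $g$.

\begin{thm}\label{thm:main}
There is a finitely generated non-amenable torsion group $G$ with the following property. For every $\epsilon>0$, the group $G$ has an ergodic pmp action which generates $\RR_0$ and satisfies
$$\mu(\Fix(g))\leq\epsilon\quad\text{for all }g\in G\setminus\{1\}.$$
In particular, $[\RR_0]$ contains a discrete non-amenable subgroup.
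\end{thm}

Thus the characterization of amenability by free hyperfinite actions breaks down as soon as the bound $0$ on the measure of fixed point sets is replaced by a positive one. Since $G$ is a torsion group, the theorem is compatible with Thom's conjecture on free subgroups, which we do not address. The closest earlier result is due to Carderi and Thom \cite{CT}, who found a discrete free subgroup in an analogue of $[\RR_0]$ built from matrices over a finite field with the rank metric.

\subsection{Random amenable quotients}

We derive Theorem \ref{thm:main} from a statement about groups alone. A \textbf{random normal subgroup} of a countable group $\Gamma$ is a family $(N_\omega)$ of normal subgroups, indexed by a standard probability space $(\Omega,\PP)$, such that $\{\omega:\gamma\in N_\omega\}$ is Borel for every $\gamma\in\Gamma$.

\begin{thm}\label{thm:random}
There is a finitely generated, residually finite, non-amenable torsion group $\Gamma$ which has, for every $\epsilon>0$, a random normal subgroup $(N_\omega)$ such that
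\begin{enumerate}[(1)]
\item $\Gamma/N_\omega$ is amenable for every $\omega$;
\item $\PP(\gamma\in N_\omega)\leq\epsilon$ for every $\gamma\in\Gamma\setminus\{1\}$.
\end{enumerate}
\end{thm}

The proof follows the spectral gap of the regular representation along an infinite sequence of wreath recursions. One step of the construction (Proposition \ref{prop:step}) starts from a quotient $H$ of a fixed free group, and produces a new quotient inside $H\wr\Sym(V)$, for some finite set $V$. If the gap of $H$ is at least a certain absolute constant, then so is the gap of the new group. However, the gap becomes tiny once we discard a suitable random invariant subset of $V$, although each given point of $V$ is very unlikely to be discarded. As a function of the part of $V$ that we keep, the gap thus behaves like the pathological submeasures of Herer and Christensen \cite{HC}. Arranging this is the main point of the article.

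Several tools are borrowed. Groups defined by level-dependent wreath recursions go back to Grigorchuk \cite{Gri}; see \cite{BGH} for the increasing sequence of kernels that we use. Placing two finite groups at distant sites of a wreath product is the basis of the diagonal products of Brieussel and Zheng \cite{BZ}. Estimating gaps through bounded products of subgroups is the method of Shalom \cite{Sha} and Kassabov \cite{Kas}, and angles between spaces of invariant vectors were used for the same purpose by Dymara and Januszkiewicz \cite{DJ}. The one deep input of Theorem \ref{thm:random} is Kassabov's theorem that symmetric groups are expanders.

\subsection{Two consequences}

Theorem \ref{thm:main} determines which full groups have discrete non-amenable subgroups, without any ergodicity assumption. A pmp equivalence relation is \textbf{finite} if almost all its classes are finite, and \textbf{aperiodic} if almost all its classes are infinite.

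\begin{cor}\label{cor:all}
For a pmp equivalence relation $\RR$, the following are equivalent.
\begin{enumerate}[(1)]
\item $\RR$ is not finite.
\item $[\RR]$ contains a discrete non-amenable subgroup.
\item $[\RR]$ contains an infinite finitely generated discrete subgroup.
\end{enumerate}
If $\RR$ is aperiodic, then the subgroup in (2) can be taken $\delta$-discrete for any $\delta<1$.
\end{cor}

The first non-amenable residually finite torsion groups were found by Ershov \cite{Ers}, whose groups are non-amenable because they have infinite Kazhdan quotients. The group $\Gamma$ is of a different nature. Recall that a \textbf{subquotient} of a group is a quotient of one of its subgroups, and that an infinite group is \textbf{just-infinite} if all its proper quotients are finite.

\begin{cor}\label{cor:subquotient}
Let $\Gamma$ be the non-amenable group from Theorem \ref{thm:random}. Then every simple or just-infinite subquotient of $\Gamma$ is amenable, and every subquotient of $\Gamma$ with property (T) is finite.
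\end{cor}

Our examples rely on an abundance of commuting subgroups and on infinitely many relations, which leads to the following question.

\begin{qu}
Can a discrete non-amenable subgroup of $[\RR_0]$ be simple? Can it be finitely presented?
\end{qu}

\subsection{Notations and preliminaries}

The left regular representation of a countable group $H$ on $\ell^2(H)$ is denoted by $\lambda$. If $A$ is a finite subgroup of $H$, then $p_A=\frac1{\abs A}\sum_{a\in A}\lambda(a)$ is the orthogonal projection onto the $A$-invariant vectors.

Given a finite set $V$, we view the \textbf{wreath product} $H\wr\Sym(V)$ as the group of permutations $g$ of $V\times H$ of the form
$$g(v,h)=(g\cdot v,\; g|_v\,h),$$
where $v\mapsto g\cdot v$ is a permutation of $V$. The elements $g|_v\in H$ are the \textbf{sections} of $g$, and they satisfy $(gg')|_v=g|_{g'\cdot v}\,g'|_v$. We identify $\Sym(V)$ with the subgroup of elements whose sections are all trivial, and $H^V$ with the subgroup acting trivially on $V$. An element is \textbf{supported} on $W\subseteq V$ if it fixes every point of $(V\setminus W)\times H$. Elements supported on disjoint sets commute. If a subgroup preserves $W$, then restriction to $W$ is a homomorphism from this subgroup to $H\wr\Sym(W)$.

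We will use the three following results. The first one is stated in terms of Kazhdan constants, and we allow repetitions in generating tuples.

\begin{thm}[{Kassabov \cite[Thm. 3]{Kas}}]\label{thm:kassabov}
There are constants $L\in\N$ and $M\geq1$ such that every finite symmetric group has a generating tuple $(\sigma_1,\dots,\sigma_L)$ with the following property. For every unitary representation $\pi$ of this group and every vector $\xi$, the distance from $\xi$ to the space of invariant vectors is at most $M\max_i\norm{\pi(\sigma_i)\xi-\xi}$.
\end{thm}

We call such a tuple an \textbf{expanding tuple}.

\begin{thm}[{Connes-Feldman-Weiss \cite{CFW}, see \cite[Sec. 9 and 10]{KM}}]\label{thm:cfw}
Consider a pmp action on $(X,\mu)$ of a group generated by a finite set $S$. Suppose that for every $\delta>0$, one can assign in a Borel way to each $x\in X$ a probability measure $\rho_x$ on its orbit, so that $\norm{\rho_{sx}-\rho_x}_1\leq\delta$ for all $s\in S$ and almost all $x$. Then the orbit equivalence relation is hyperfinite.
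\end{thm}

\begin{thm}[{Dye \cite{Dye}, see \cite[Prop. 2.4]{LM}}]\label{thm:dye}
Every aperiodic pmp equivalence relation contains a subrelation isomorphic to $\Delta_Y\times\RR_0$, where $\Delta_Y$ is the equality relation on a standard probability space $Y$, possibly with atoms.
\end{thm}

\section{Spectral gaps and wreath recursions}

Throughout the article, $\F$ is the free group on a set $S$ of cardinality $3L+1$, where $L$ comes from Theorem \ref{thm:kassabov}. The word length of $w\in\F$ is denoted by $\len(w)$.

\subsection{The gap of a normal subgroup}

\begin{df}
The \textbf{gap} of a homomorphism $\varphi$ from $\F$ to a countable group $H$ is
$$\kappa(\varphi)=\inf_{\xi}\ \max_{s\in S}\norm{\lambda(\varphi(s))\xi-\xi},$$
where $\xi$ ranges over the unit vectors of $\ell^2(H)$. If $N$ is a normal subgroup of $\F$, then $\kappa(N)$ denotes the gap of the quotient map $\F\to\F/N$.
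\end{df}

By the usual characterization of amenability through almost invariant vectors, $\kappa(N)=0$ iff $\F/N$ is amenable. In particular $\kappa(\{1\})>0$, and we fix the constant
$$\kappa_0=\min\left(\kappa(\{1\}),\frac1{40M}\right).$$

The next two lemmas are standard. Both use the following operation. Given a map $\pi:Y\to Y'$ between countable sets and $\xi\in\ell^2(Y)$, let $\pi_*\xi\in\ell^2(Y')$ be the function whose value at $y'$ is the $\ell^2$-norm of the restriction of $\xi$ to $\pi\inv(y')$. The map $\pi_*$ preserves norms and is $1$-Lipschitz. It is equivariant whenever $\pi$ is.

\begin{lem}\label{lem:gap}
Let $N$, $N'$ and $N_1\subseteq N_2\subseteq\cdots$ be normal subgroups of $\F$.
\begin{enumerate}[(i)]
\item If $N\subseteq N'$, then $\kappa(N)\geq\kappa(N')$.
\item For every homomorphism $\varphi:\F\to H$, we have $\kappa(\varphi)=\kappa(\ker\varphi)$.
\item $\kappa(N\cap N')\leq\kappa(N)+\kappa(N')$.
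\item $\kappa\left(\bigcup_iN_i\right)=\inf_i\kappa(N_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), push vectors forward along $\F/N\to\F/N'$. For (ii), do the same along the inclusion $\varphi(\F)\to H$, and along the equivariant map $H\to\varphi(\F)$ given by a choice of right coset representatives. For (iii), apply (ii) to $\F\to\F/N\times\F/N'$ and use vectors of the form $\xi\otimes\xi'$.

In (iv), put $N_\infty=\bigcup_i N_i$. One inequality follows from (i). For the other one, let $\xi\in\ell^2(\F/N_\infty)$ be a finitely supported unit vector, and lift its support bijectively to a finite set $J\subseteq\F$. For $i$ large, two elements of $J\cup SJ$ are congruent modulo $N_i$ iff they are congruent modulo $N_\infty$. Then $\xi$ lifts to a unit vector of $\ell^2(\F/N_i)$ which each $s\in S$ moves by the same amount as it moves $\xi$. Finitely supported vectors are dense, so we are done.
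\end{proof}

\begin{lem}\label{lem:angle}
Let $A$ and $B$ be finite subgroups of a countable group $H$. Then $\norm{p_Ap_B}$ is unchanged if $H$ is replaced by a subgroup containing $A$ and $B$. Moreover, for every homomorphism $\pi:\la A,B\ra\to H'$ we have
$$\norm{p_Ap_B}\leq\norm{p_{\pi(A)}p_{\pi(B)}}.$$
\end{lem}

\begin{proof}
The regular representation of $H$ restricts on each subgroup to a multiple of the regular representation of that subgroup, which gives the first assertion. So we may assume that $H=\la A,B\ra$. The triangle inequality in each fibre of $\pi$ then yields the pointwise bound $\pi_*(p_Ap_B\xi)\leq p_{\pi(A)}p_{\pi(B)}\pi_*\xi$, and we conclude by taking norms.
\end{proof}

\subsection{Recursions}\label{sec:recursions}

A \textbf{recursion} on a non-empty finite set $V$ is a homomorphism $\psi:\F\to\F\wr\Sym(V)$. When $\psi$ is understood, we write $w\cdot v$ and $w|_v$ instead of $\psi(w)\cdot v$ and $\psi(w)|_v$. For a normal subgroup $N$ of $\F$, we put
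$$\psi^*N=\{w\in\F: w\cdot v=v\text{ and }w|_v\in N\text{ for all }v\in V\}.$$
This is the kernel of the induced homomorphism $\F\to(\F/N)\wr\Sym(V)$, and it increases with $N$. In particular $\psi^*\{1\}=\ker\psi$. If $W\subseteq V$ is non-empty and $\F$-invariant, we denote by $\psi_W$ the recursion on $W$ obtained by restriction. We have $\psi^*N\subseteq\psi_W^*N$.

Two recursions $\psi$ on $V$ and $\psi'$ on $V'$ can be composed into a recursion $\psi\otimes\psi'$ on $V\times V'$, defined by
$$w\cdot(v,v')=(w\cdot v,\ w|_v\cdot v')\qquad\text{and}\qquad w|_{(v,v')}=(w|_v)|_{v'}.$$
It is clear from these formulas that $(\psi\otimes\psi')^*N=\psi^*(\psi'^*N)$.

Finally, we let
$$C(\psi)=1+\max_{s\in S}\sum_{v\in V}\len(s|_v).$$
Note that $\len(w|_v)\leq C(\psi)\len(w)$ for all $w\in\F$ and $v\in V$.

\begin{lem}\label{lem:upper}
For every recursion $\psi$, every non-empty invariant set $W$ and every normal subgroup $N$ of $\F$, we have $\kappa(\psi_W^*N)\leq C(\psi)\kappa(N)$.
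\end{lem}

\begin{proof}
Since $C(\psi_W)\leq C(\psi)$, we may assume that $W=V$. Let $\xi\in\ell^2(\F/N)$ be a unit vector which each $s\in S$ moves by at most $\delta$. An element of the wreath product is determined by a permutation and its sections, so
$$\ell^2\big((\F/N)\wr\Sym(V)\big)=\bigoplus_{\sigma\in\Sym(V)}\ell^2(\F/N)^{\otimes V}.$$
Let $\zeta$ be the unit vector all of whose components equal $\xi^{\otimes V}/\sqrt{\abs V!}$. A generator $s$ permutes the summands, and on the summand of index $\sigma$ it applies $\bigotimes_v\lambda(s|_{\sigma(v)})$. This operator moves $\xi^{\otimes V}$ by at most $\delta\sum_v\len(s|_v)$. So $s$ moves $\zeta$ by at most $C(\psi)\delta$, and Lemma \ref{lem:gap} (ii) concludes the proof.
\end{proof}

\subsection{Two almost orthogonal finite subgroups}

The next lemma turns a small gap for $S$ into an almost optimal gap for a pair of large finite groups.

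\begin{lem}\label{lem:orthogonal}
For every $\theta>0$, there are a finite set $U$ and two subgroups $A,B$ of $\F\wr\Sym(U)$, both isomorphic to $\Sym(U)$, with the following property. Whenever $\kappa(N)\geq\kappa_0$, the images of $A$ and $B$ in $(\F/N)\wr\Sym(U)$ satisfy $\norm{p_Ap_B}\leq\theta$.
\end{lem}

\begin{proof}
Let $U_0=S\sqcup\{o\}$, and define $f_0\in\F^{U_0}$ by $f_0(o)=1$ and $f_0(s)=s$ for $s\in S$. Put $B_0=\Sym(U_0)$ and $A_0=f_0B_0f_0\inv$. Fix $N$ with $\kappa(N)\geq\kappa_0$, and use the same letters for images modulo $N$.

For $s\in S$, let $\tau_s\in B_0$ be the transposition which exchanges $o$ and $s$, and let $a_s=f_0\tau_sf_0\inv\in A_0$. The element $\tau_sa_s$ acts trivially on $U_0$, and its section at $o$ is $f_0(s)f_0(o)\inv=s$. So the homomorphism $\varphi:\F\to(\F/N)\wr\Sym(U_0)$ given by $\varphi(s)=\tau_sa_s$ has its kernel inside $N$. By Lemma \ref{lem:gap}, $\kappa(\varphi)\geq\kappa_0$. Hence for every $B_0$-invariant unit vector $\xi$ there is $s\in S$ such that
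$$\kappa_0\leq\norm{\lambda(\tau_sa_s)\xi-\xi}=\norm{\lambda(a_s)\xi-\xi}\leq2\norm{\xi-p_{A_0}\xi}.$$
It follows that $\norm{p_{A_0}p_{B_0}}^2\leq1-\kappa_0^2/4$.

Now choose $k$ such that $(1-\kappa_0^2/4)^{k/2}\leq\theta$. Let $U=U_0\times\{1,\dots,k\}$, define $f\in\F^U$ by $f(u,i)=f_0(u)$, and put $B=\Sym(U)$ and $A=fBf\inv$. None of these depends on $N$. The direct power $\big((\F/N)\wr\Sym(U_0)\big)^k$ is a subgroup of $(\F/N)\wr\Sym(U)$, and $A_0^k\subseteq A$, $B_0^k\subseteq B$. Using Lemma \ref{lem:angle} to compute in this subgroup, we get
$$\norm{p_Ap_B}\leq\norm{p_{A_0^k}\,p_{B_0^k}}=\norm{(p_{A_0}p_{B_0})^{\otimes k}}=\norm{p_{A_0}p_{B_0}}^k\leq\theta.\qedhere$$
\end{proof}

\section{A recursion whose gap is lost by random restriction}

This section contains the core of the argument. Conditions (a) to (c) below are the important ones. Conditions (d) and (e) only serve to make $\Gamma$ torsion and residually finite.

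\begin{prop}\label{prop:step}
Let $\epsilon>0$ and $\ell\in\N$. There are a recursion $\psi$ on a finite set $V$ and a random non-empty invariant subset $W$ of $V$ such that the following conditions hold.
\begin{enumerate}[(a)]
\item For every normal subgroup $N$ of $\F$, if $\kappa(N)\geq\kappa_0$ then $\kappa(\psi^*N)\geq\kappa_0$.
\item For every $v\in V$, we have $\PP(v\notin W)\leq\epsilon$.
\item For every value of $W$, we have $\kappa(\ker\psi_W)\leq\epsilon$.
\item If $\len(w)\leq\ell$, then $\psi(w)$ has finite order.
\item If $\len(w)\leq\ell$ and $w\neq1$, then $w$ acts non-trivially on $V$.
\end{enumerate}
\end{prop}

\begin{proof}[Sketch of the construction]
Some of the generators move a walker in a finite lamplighter group $Q$. Let $Z\subseteq Q$ be the set of elements with at least a quarter of their lamps on. The set $V$ has one invariant piece for each $m\in Z$, and this piece consists of copies of $U$ indexed by $Q$. When the walker is at $q$, the remaining generators let $A$ act on the copy of index $q$ and $B$ on the copy of index $qm$.

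If the walker stays in a set $D$ no two elements of which differ by $m$, then $A$ and $B$ never meet in this piece, and only a finite group is generated there. Conversely, Lemma \ref{lem:orthogonal} makes a meeting so costly that an almost invariant vector must describe a set $D$ which avoids it in every piece. Such a set lies in a translate of $Q\setminus Z$, and is therefore far from being invariant. This gives (a). On the other hand, freezing a few random lamps defines an almost invariant set $D$ which is suitable for any given $m$ with high probability. We obtain $W$ by discarding the pieces for which it is not.
\end{proof}

\subsection{Definition of the recursion}

Choose an integer $r$ so large that the numbers $n=r!$ and $j=\lceil\sqrt n\rceil$ satisfy
\begin{equation}\label{eq:parameters}
n\left(\tfrac34\right)^j\leq\epsilon,\qquad\frac{2j}n\leq\epsilon^2,\qquad2^{r+1}\ell<\frac n4.
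\end{equation}
Let $P=\Sym(r)$, and let $Q=(\Z/2\Z)^P\rtimes P$. The elements of $Q$ are the pairs $(c,p)$ with $c:P\to\Z/2\Z$ and $p\in P$, and the product is
$$(c,p)(c',p')=(c+p\cdot c',pp'),\qquad\text{where }(p\cdot c')(x)=c'(p\inv x).$$
For $x\in P$, let $e_x$ be the characteristic function of $\{x\}$. We put $t=(e_1,1)$ and $t_x=xtx\inv=(e_x,1)$. Then
\begin{equation}\label{eq:flips}
t_x(c,p)=(c+e_x,p)\qquad\text{and}\qquad(c,p)t=(c+e_p,p).
\end{equation}
The \textbf{weight} $\wt(q)$ of $q=(c,p)$ is the number of $x\in P$ such that $c(x)=1$. It satisfies $\wt(qq')\leq\wt(q)+\wt(q')$. We let
$$Z=\{q\in Q:\wt(q)\geq n/4\}\qquad\text{and}\qquad\theta=\frac1{40\sqrt{\abs Z}}.$$

Let $U$, $A$ and $B$ be given by Lemma \ref{lem:orthogonal} for this value of $\theta$, and put
$$V=Z\times Q\times U.$$
The sets $V_{m,q}=\{m\}\times\{q\}\times U$ are called \textbf{blocks}, and we identify each of them with $U$. We view $Q$ as a subgroup of $\Sym(V)$, acting by left multiplication on the second coordinate. For $q\in Q$, we define two embeddings $\alpha_q$ and $\beta_q$ of $\F\wr\Sym(U)$ into $\F\wr\Sym(V)$:
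\begin{itemize}
\item $\alpha_q(g)$ acts as $g$ on each block $V_{m,q}$, $m\in Z$, and is trivial elsewhere;
\item $\beta_q(g)$ acts as $g$ on each block $V_{m,qm}$, $m\in Z$, and is trivial elsewhere.
\end{itemize}
For all $q,q'\in Q$ we have
\begin{equation}\label{eq:conjugation}
q'\alpha_q(g)q'^{-1}=\alpha_{q'q}(g)\qquad\text{and}\qquad q'\beta_q(g)q'^{-1}=\beta_{q'q}(g).
\end{equation}

The groups $P$, $\alpha_1(A)$ and $\beta_1(B)$ are isomorphic to finite symmetric groups. We define the recursion $\psi$ by sending one element of $S$ to $t$, and the $3L$ other ones to expanding tuples of these three groups. For every $Z'\subseteq Z$, the set $Z'\times Q\times U$ is invariant.

\subsection{Finite subgroups and F\o lner sets}

\begin{lem}\label{lem:finite}
Let $Z'\subseteq Z$ and $D\subseteq Q$ be such that $q'^{-1}q\notin Z'$ for all $q,q'\in D$. Then the restrictions to $Z'\times Q\times U$ of the groups $\alpha_q(A)$ and $\beta_q(B)$, for $q\in D$, generate a finite group.
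\end{lem}

\begin{proof}
Fix $m\in Z'$. The blocks $V_{m,q}$ for $q\in D$ are distinct, and so are the blocks $V_{m,q'm}$ for $q'\in D$. No block is of both kinds, since $q=q'm$ would give $q'^{-1}q\in Z'$. So the restrictions form a finite family of finite groups with disjoint supports, and these commute with each other.
\end{proof}

Let $E$ be the set of values taken by $j$ independent uniformly distributed elements of $P$. We put
$$Z_E=\{(c,p)\in Z:\text{ for every }x\in P,\ c\text{ is not identically zero on }xE\},$$
and $W=Z_E\times Q\times U$. This is an invariant set. It is not empty, because $Z_E$ contains the elements of weight $n$.

\begin{lem}\label{lem:bc}
Conditions (b) and (c) hold.
\end{lem}

\begin{proof}
Let $m=(c,p)\in Z$. For a given $x\in P$, the probability that $c$ vanishes on $xE$ is at most $(3/4)^j$. So $\PP(m\notin Z_E)\leq n(3/4)^j\leq\epsilon$, which is (b).

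To prove (c), we fix $E$ and restrict all elements to $W$. Let
$$D=\{(c,p)\in Q: c\text{ vanishes on }E\}.$$
If $q=(c,p)$ and $q'=(c',p')$ belong to $D$, then the first coordinate of $q'^{-1}q$ is $p'^{-1}\cdot(c+c')$, which vanishes on $p'^{-1}E$. Hence $q'^{-1}q\notin Z_E$. By Lemma \ref{lem:finite}, the groups $\alpha_q(A)$ and $\beta_q(B)$, $q\in D$, generate a finite subgroup $\Lambda$ of $\F\wr\Sym(W)$. The group $\Lambda$ preserves every block, while $Q$ permutes the blocks freely, so the cosets $q\inv\Lambda$ for $q\in Q$ are pairwise disjoint. Consider the finite set
$$\Phi=\bigsqcup_{q\in D}q\inv\Lambda.$$

By (\ref{eq:conjugation}) we have $\alpha_1(g)q\inv=q\inv\alpha_q(g)$, and likewise for $\beta$. So left multiplication by $\alpha_1(A)$ or $\beta_1(B)$ preserves $q\inv\Lambda$ for each $q\in D$. Left multiplication by $g\in Q$ sends $q\inv\Lambda$ to $(qg\inv)\inv\Lambda$. Since $DP=D$, the set $\Phi$ is $P$-invariant. Finally, (\ref{eq:flips}) shows that for $(c,p)\in D$, we have $(c,p)t\notin D$ iff $p\in E$. Therefore
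$$\frac{\abs{t\Phi\,\triangle\,\Phi}}{\abs\Phi}=\frac{2\abs E}n\leq\frac{2j}n\leq\epsilon^2.$$
So each generator moves the normalized characteristic function of $\Phi$ by at most $\epsilon$, and $\kappa(\ker\psi_W)\leq\epsilon$ by Lemma \ref{lem:gap} (ii).
\end{proof}

\begin{lem}\label{lem:d}
Condition (d) holds.
\end{lem}

\begin{proof}
Let $w\mapsto\bar w$ be the homomorphism $\F\to Q$ which agrees with $\psi$ on the generators sent to $t$ or to the expanding tuple of $P$, and kills the other ones. An element of $P$ has order at most the product of its cycle lengths, hence at most $2^r$. So the elements of $Q$ have order at most $2^{r+1}$.

Suppose that $\len(w)\leq\ell$, and let $k$ be the order of $\bar w$. By (\ref{eq:parameters}), we can write $w^k=s_1\cdots s_h$ with $s_i\in S\cup S\inv$ and $h<n/4$. Put $q_i=\bar s_1\cdots\bar s_i$, so that $q_0=q_h=1$ and
$$\psi(w^k)=\prod_{i=1}^hq_{i-1}\,\psi(s_i)\,q_i\inv.$$
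By (\ref{eq:conjugation}), the factor of index $i$ is trivial or belongs to $\alpha_{q_i}(A)$ or to $\beta_{q_i}(B)$. Every $q_{i'}\inv q_i$ is a product of at most $h$ elements of $P\cup\{t\}$, so its weight is less than $n/4$. Thus Lemma \ref{lem:finite} applies with $Z'=Z$ and $D=\{q_0,\dots,q_h\}$, and $\psi(w^k)$ lies in a finite group.
\end{proof}

\subsection{Preservation of the gap}

\begin{lem}\label{lem:a}
Condition (a) holds.
\end{lem}

\begin{proof}
Suppose that $\kappa(N)\geq\kappa_0$. We work in the regular representation of $(\F/N)\wr\Sym(V)$, and use the same letters for images modulo $N$. Assume by contradiction that $\kappa(\psi^*N)<\kappa_0$. By Lemma \ref{lem:gap} (ii), there is a unit vector $\xi$ such that $\norm{\lambda(\psi(s))\xi-\xi}\leq\frac1{40M}$ for all $s\in S$.

Put $a_q=p_{\alpha_q(A)}$ for $q\in Q$, and $b=p_{\beta_1(B)}$. By Theorem \ref{thm:kassabov},
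\begin{equation}\label{eq:almost}
\norm{\xi-a_1\xi}\leq\frac1{40},\qquad\norm{\xi-b\xi}\leq\frac1{40},\qquad\norm{\xi-p_P\xi}\leq\frac1{40}.
\end{equation}
The last inequality shows that each $x\in P$ moves $\xi$ by at most $\frac2{40}$. Since $t$ moves it by at most $\frac1{40}$, we get
\begin{equation}\label{eq:tx}
\norm{\lambda(t_x)\xi-\xi}\leq\frac18\qquad\text{for all }x\in P.
\end{equation}

The groups $\alpha_q(A)$ have disjoint supports, so the projections $a_q$ commute with each other. For $D\subseteq Q$, let
$$\Pi_D=\prod_{q\in D}a_q\prod_{q\notin D}(1-a_q).$$
These are pairwise orthogonal projections whose sum is the identity, and $a_q=\sum_{D\ni q}\Pi_D$. By (\ref{eq:conjugation}) we have $\lambda(q)\Pi_D\lambda(q)\inv=\Pi_{qD}$. Let $\mathbf D$ be the random subset of $Q$ whose law is given by
$$\PP(\mathbf D=D)=\norm{\Pi_D\xi}^2.$$
For $x\in P$ and a non-empty $D\subseteq Q$, let $h_x(D)$ be the proportion of elements $(c,p)$ of $D$ such that $c(x)=1$. Put $h_x(\emptyset)=\frac12$, and let $h=\frac1n\sum_{x\in P}h_x$. If $D$ is non-empty, then $h(D)$ is the average of $\wt(q)/n$ over $q\in D$. We will obtain two incompatible estimates on $\EE\,h(\mathbf D)$.

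\begin{step}
We have $\EE\,h(\mathbf D)\geq\frac38$.
\end{step}

Fix $x\in P$. The operator $T=\sum_Dh_x(D)\Pi_D$ satisfies $0\leq T\leq1$ and $\la T\xi,\xi\ra=\EE\,h_x(\mathbf D)$. By (\ref{eq:flips}), we have $h_x(t_xD)=1-h_x(D)$ for all $D$. Since $t_x$ is an involution, this gives $\lambda(t_x)T\lambda(t_x)=1-T$. Writing $\xi'=\lambda(t_x)\xi$ and using (\ref{eq:tx}), we get
$$1-2\la T\xi,\xi\ra=\la T\xi',\xi'\ra-\la T\xi,\xi\ra\leq2\norm{\xi'-\xi}\leq\frac14.$$
So $\EE\,h_x(\mathbf D)\geq\frac38$, and we average over $x$.

\begin{step}
We have $\EE\,h(\mathbf D)\leq\frac14+\frac1{1600}+\frac1{400}$.
\end{step}

Let $m\in Z$. The groups $\alpha_m(A)$ and $\beta_1(B)$ preserve the block $V_{m,m}$, and they act on it as $A$ and $B$ respectively. Lemma \ref{lem:angle}, applied to the restriction to this block, and Lemma \ref{lem:orthogonal} give $\norm{a_mb}\leq\theta$.

Let $R$ be the sum of the projections $\Pi_D$ over the sets $D$ which meet $Z$. Then $R\leq\sum_{m\in Z}a_m$, so
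$$\norm{Rb\xi}^2\leq\sum_{m\in Z}\norm{a_mb\xi}^2\leq\abs Z\theta^2=\frac1{1600}.$$
Together with (\ref{eq:almost}), this yields $\norm{R\xi}\leq\frac1{20}$. Hence
$$\PP(\mathbf D\cap Z\neq\emptyset)=\norm{R\xi}^2\leq\frac1{400}\qquad\text{and}\qquad\PP(1\notin\mathbf D)=\norm{\xi-a_1\xi}^2\leq\frac1{1600}.$$
Outside of these two events, $\mathbf D$ is non-empty and all its elements have weight less than $n/4$, so that $h(\mathbf D)<\frac14$. As $h\leq1$, the estimate follows.

\medskip

The two steps contradict each other, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
By Lemmas \ref{lem:bc}, \ref{lem:d} and \ref{lem:a}, only condition (e) is missing. Since $\F$ is residually finite, it has a finite index normal subgroup $N_0$ which contains no non-trivial element of length at most $\ell$. We add a copy of $\F/N_0$ to both $V$ and $W$, and let $\F$ act on it by left multiplication with trivial sections. Now (e) holds, and (b) and (d) are clearly preserved. The subgroups $\psi^*N$ and $\ker\psi_W$ get replaced by their intersections with $N_0$. So (a) is preserved by Lemma \ref{lem:gap} (i), and (c) is preserved by Lemma \ref{lem:gap} (iii), because $\kappa(N_0)=0$.
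\end{proof}

\section{A non-amenable group with large amenable quotients}

We now iterate Proposition \ref{prop:step} in order to prove Theorem \ref{thm:random}. It suffices to treat the case $\epsilon=\frac12$. Indeed, the intersection of $k$ independent copies of a random normal subgroup which works for $\frac12$ contains each non-trivial element with probability at most $2^{-k}$. The corresponding quotient is amenable, since it embeds into a product of $k$ amenable groups.

\subsection{The construction}

We choose recursions $\psi_i$ on finite sets $V_i$ by induction on $i\geq1$. We write
$$\Psi_i=\psi_1\otimes\cdots\otimes\psi_i\qquad\text{and}\qquad T_i=V_1\times\cdots\times V_i,$$
with the convention that $T_0$ is a point and $\Psi_0$ is the identity of $\F$. Once $\Psi_{i-1}$ is known, we apply Proposition \ref{prop:step} with
$$\epsilon_i=\frac{2^{-i-1}}{C(\Psi_{i-1})}\qquad\text{and}\qquad\ell_i=i\cdot\abs{T_{i-1}}!\cdot C(\Psi_{i-1}).$$
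This provides $\psi_i$ and a random invariant subset $W_i$ of $V_i$. Let $(\Omega,\PP)$ be the space of sequences $\omega=(W_1,W_2,\dots)$, where the $W_i$ are taken independent. The set $T_i^\omega=W_1\times\cdots\times W_i$ is invariant for $\Psi_i$, and we let $\Psi_i^\omega$ be the restriction of $\Psi_i$ to it.

Put $K_i=\ker\Psi_i$ and $K_i^\omega=\ker\Psi_i^\omega$. By Section \ref{sec:recursions},
\begin{equation}\label{eq:kernels}
K_i=\Psi_{i-1}^*(\ker\psi_i)\qquad\text{and}\qquad K_i^\omega=(\Psi_{i-1}^\omega)^*\big(\ker(\psi_i)_{W_i}\big).
\end{equation}
In particular both sequences are increasing, and $K_i\subseteq K_i^\omega$. We can thus define
$$K=\bigcup_iK_i,\qquad K^\omega=\bigcup_iK_i^\omega,\qquad\Gamma=\F/K,\qquad N_\omega=K^\omega/K.$$
The condition $w\in K_i^\omega$ only involves $W_1,\dots,W_i$, so $(N_\omega)$ is a random normal subgroup of the finitely generated group $\Gamma$.

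\subsection{Proof of Theorem \ref{thm:random}}

\textit{The group $\Gamma$ is not amenable.} We have $K_i=\psi_1^*\cdots\psi_i^*\{1\}$ and $\kappa(\{1\})\geq\kappa_0$. Applying condition (a) successively to $\psi_i,\dots,\psi_1$, we get $\kappa(K_i)\geq\kappa_0$. By Lemma \ref{lem:gap} (iv), $\kappa(K)\geq\kappa_0>0$.

\medskip

\textit{Each quotient $\Gamma/N_\omega$ is amenable.} By (\ref{eq:kernels}), Lemma \ref{lem:upper} and condition (c),
$$\kappa(K^\omega)\leq\kappa(K_i^\omega)\leq C(\Psi_{i-1})\,\epsilon_i=2^{-i-1}$$
for all $i$. So $\kappa(K^\omega)=0$, which means that $\F/K^\omega=\Gamma/N_\omega$ is amenable.

\medskip

\textit{Non-trivial elements survive with probability at least $\frac12$.} Let $w\in\F\setminus K$, and fix $i$. Since $w\notin K_i$, there is $v\in T_i$ such that $w\cdot v\neq v$ or $w|_v\neq1$. If $v\in T_i^\omega$, then $w\notin K_i^\omega$. Condition (b) thus gives
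$$\PP(w\in K_i^\omega)\leq\PP(v\notin T_i^\omega)\leq\epsilon_1+\cdots+\epsilon_i\leq\frac12.$$
These events increase with $i$, so $\PP(w\in K^\omega)\leq\frac12$.

\medskip

\textit{The group $\Gamma$ is torsion.} Let $w\in\F$, take $i\geq\max(1,\len(w))$, and let $u$ be the power of $w$ with exponent $\abs{T_{i-1}}!$. Then $u$ acts trivially on $T_{i-1}$, and its sections $u|_v$ for $v\in T_{i-1}$ have length at most $\ell_i$. By condition (d), there is $k\geq1$ such that $(u|_v)^k\in\ker\psi_i$ for all $v\in T_{i-1}$. Since $u^k|_v=(u|_v)^k$, formula (\ref{eq:kernels}) shows that $u^k\in K_i$.

\medskip

\textit{The group $\Gamma$ is residually finite.} An element of $K_i$ acts trivially on $T_i$ with trivial sections, so it acts trivially on $T_{i'}$ for every $i'$. Hence $\Gamma$ acts on each of these finite sets. Let $w\in\F\setminus K$ and $i\geq\len(w)$. Since $w\notin K_{i-1}$, either $w$ acts non-trivially on $T_{i-1}$, or one of its sections at a point of $T_{i-1}$ is non-trivial. Such a section has length at most $\ell_i$, so it acts non-trivially on $V_i$ by condition (e). In both cases $w$ acts non-trivially on $T_i$.

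\medskip

This completes the proof of Theorem \ref{thm:random}.\qed

\section{Consequences}

\subsection{An ergodic hyperfinite action}

We first turn a random normal subgroup into an action. For this we use Bernoulli shifts over coset spaces, as Ab\'ert, Glasner and Vir\'ag do for invariant random subgroups in \cite{AGV}.

\begin{lem}\label{lem:action}
Let $\Gamma$ and $(N_\omega)$ be as in Theorem \ref{thm:random}, for some $\epsilon>0$. There is a pmp action of $\Gamma$ on a non-atomic standard probability space $(Y,\nu)$ which satisfies the hypothesis of Theorem \ref{thm:cfw}, and such that $\nu(\Fix(\gamma))\leq\epsilon$ for all $\gamma\neq1$.
\end{lem}

\begin{proof}
Let $Y$ be the Borel set of pairs $(\omega,z)\in\Omega\times[0,1]^\Gamma$ such that for all $\gamma,\gamma'\in\Gamma$, we have $z(\gamma)=z(\gamma')$ iff $\gamma N_\omega=\gamma'N_\omega$. The group $\Gamma$ acts on $Y$ by shifting $z$, and the stabilizer of $(\omega,z)$ is $N_\omega$.

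To define $\nu$, enumerate $\Gamma$, and pick $\omega$ according to $\PP$ along with independent uniform variables $(z_0(\gamma))_{\gamma\in\Gamma}$ in $[0,1]$. Let $z(\gamma)$ be the value of $z_0$ at the first element of $\gamma N_\omega$, and let $\nu$ be the law of $(\omega,z)$. Conditionally on $\omega$, the values of $z$ on the cosets of $N_\omega$ are independent and uniform. So $\nu$ is a non-atomic invariant probability measure on $Y$, and
$$\nu(\Fix(\gamma))=\PP(\gamma\in N_\omega)\leq\epsilon\qquad\text{for all }\gamma\neq1.$$

Let $\delta>0$. Since $\Gamma/N_\omega$ is amenable, there is a finitely supported probability measure $m$ on $\Gamma$, with rational weights, whose image $\bar m$ in $\Gamma/N_\omega$ satisfies $\norm{\bar ms-\bar m}_1\leq\delta$ for all $s\in S$. There are countably many candidates, and for each of them this is a Borel condition on $\omega$. Let $m_\omega$ be the first suitable one. For $y=(\omega,z)$, let $\rho_y$ be the image of $m_\omega$ under $\gamma\mapsto\gamma y$. This map factors through $\Gamma/N_\omega$, so $\norm{\rho_{sy}-\rho_y}_1\leq\norm{\bar m_\omega s-\bar m_\omega}_1\leq\delta$.
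\end{proof}

This action is not ergodic, since it preserves $\omega$. We remedy this by taking a wreath product.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H$ be an infinite finitely generated amenable torsion group, for instance the first Grigorchuk group \cite{Gri}, and let $S_H$ be a finite generating set of $H$. Put
$$G=\Big(\bigoplus_H\Gamma\Big)\rtimes H.$$
This is a torsion group, being an extension of torsion groups. It contains $\Gamma$, so it is not amenable. It is generated by $S_H$ and by the image of $S$ in the copy of $\Gamma$ of index $1\in H$.

Fix $\epsilon\in(0,1)$, let $(Y,\nu)$ be given by Lemma \ref{lem:action}, and put $(X,\mu)=(Y,\nu)^H$. We let $\bigoplus_H\Gamma$ act coordinatewise and $H$ act by $(hx)_k=x_{h\inv k}$. This defines a pmp action of $G$, which is ergodic because the Bernoulli shift of $H$ already is.

Let $g=(\gamma_k)_{k\in H}\cdot h$ be a non-trivial element of $G$. If $h\neq1$, choose $k$ such that $\gamma_k=1$. Every fixed point $x$ of $g$ satisfies $x_k=x_{h\inv k}$, so $\Fix(g)$ is null since $\nu$ is non-atomic. If $h=1$, choose $k$ such that $\gamma_k\neq1$. Then $\mu(\Fix(g))\leq\nu(\Fix(\gamma_k))\leq\epsilon$.

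We now check the hypothesis of Theorem \ref{thm:cfw}. Let $\delta>0$, and let $y\mapsto\rho_y$ be given by Lemma \ref{lem:action} for this $\delta$. Let $\Phi\subseteq H$ be a non-empty finite set such that $\abs{\Phi h\,\triangle\,\Phi}\leq\delta\abs\Phi$ for all $h\in S_H$. For $x\in X$, let $\rho'_x$ be the law of the point obtained from $x$ by replacing each coordinate $x_k$ with $k\in\Phi$, independently, by a point of law $\rho_{x_k}$. Put
$$\rho''_x=\frac1{\abs\Phi}\sum_{k\in\Phi}\rho'_{kx},$$
which is a probability measure on the $G$-orbit of $x$. For $h\in S_H$, we have $\norm{\rho''_{hx}-\rho''_x}_1\leq\abs{\Phi h\,\triangle\,\Phi}/\abs\Phi\leq\delta$. For $s\in S$ and $k\in\Phi$, the point $ksx$ is obtained from $kx$ by applying $s$ to the coordinate of index $k$. As this index lies in $\Phi$, we get $\norm{\rho'_{ksx}-\rho'_{kx}}_1\leq\delta$, and so $\norm{\rho''_{sx}-\rho''_x}_1\leq\delta$.

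The orbit equivalence relation of $G$ is therefore hyperfinite. It is ergodic and $\mu$ is non-atomic, so it is isomorphic to $\RR_0$ by Dye's theorem. Finally, distinct elements of $G$ are at uniform distance at least $1-\epsilon$, so $G$ embeds into $[\RR_0]$ as a discrete subgroup.
\end{proof}

\subsection{Arbitrary pmp equivalence relations}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Suppose that $\RR$ is not finite, and let $X_\infty$ be the non-null set of points whose class is infinite. By Theorem \ref{thm:dye}, the restriction of $\RR$ to $X_\infty$ contains a copy of $\Delta_Y\times\RR_0$. Let each $g\in[\RR_0]$ act as $\mathrm{id}_Y\times g$ on $X_\infty$ and trivially elsewhere. This embeds $[\RR_0]$ into $[\RR]$ and multiplies distances by $\mu(X_\infty)$. So Theorem \ref{thm:main} yields (2), as well as the last assertion of the corollary.

A non-amenable group has a finitely generated non-amenable subgroup, so (2) implies (3).

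Finally, suppose that $\RR$ is finite, and let $\Lambda$ be a finitely generated $\delta$-discrete subgroup of $[\RR]$, where $\delta>0$. For $k$ large, the set $X_k$ of points whose class has at most $k$ elements has measure greater than $1-\delta$. The group $\Lambda$ has finitely many subgroups of index at most $k$, so their intersection $\Lambda_0$ has finite index. The elements of $\Lambda_0$ fix almost every point of $X_k$, hence $\Lambda_0$ is trivial and $\Lambda$ is finite. So (3) implies (1).
\end{proof}

\subsection{Subquotients}

Call a group \textbf{prime} if no two of its non-trivial normal subgroups commute with each other, where the two subgroups are allowed to be equal.

\begin{prop}\label{prop:prime}
Every prime subquotient of $\Gamma$ is amenable.
\end{prop}

\begin{proof}
Let $(N_\omega)$ be given by Theorem \ref{thm:random} for $\epsilon=\frac12$. Suppose that $\pi$ maps a subgroup $\Lambda$ of $\Gamma$ onto a non-amenable prime group. Each $\Lambda/(\Lambda\cap N_\omega)$ is amenable, so each $N_\omega$ contains an element of $\Lambda\setminus\ker\pi$. As $\Lambda$ is countable, there are $\gamma_1,\dots,\gamma_k\in\Lambda\setminus\ker\pi$ such that, with probability greater than $\frac12$, the subgroup $N_\omega$ contains at least one of them.

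Let $\Lambda_i$ be the normal closure of $\gamma_i$ in $\Lambda$. The iterated commutator subgroup $[\Lambda_1,[\Lambda_2,\dots,[\Lambda_{k-1},\Lambda_k]\dots]]$ has non-trivial image under $\pi$, because $\pi(\Lambda)$ is prime. So it contains some $\gamma\neq1$. This element lies in every $\Lambda_i$, hence $\PP(\gamma\in N_\omega)>\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subquotient}]
A simple group is abelian or prime. In a just-infinite group, two commuting non-trivial normal subgroups intersect in an abelian subgroup of finite index, so such a group is virtually abelian or prime. The first assertion thus follows from Proposition \ref{prop:prime}. An infinite group with property (T) is finitely generated, so it has a just-infinite quotient. This quotient is infinite and has property (T), hence it is not amenable. So the second assertion follows from the first.
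\end{proof}

\end{document}
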